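\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\title{Local Limit Theorems for Frobenius Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The aim of this paper is to strengthen the limit theorem for Frobenius numbers to a local limit theorem. We first fix the notation and recall what is known.

\medskip
Let $n\ge3$ and $m=n-1$. For a vector $a=(a_1,\dots,a_n)$ of positive integers with greatest common divisor $1$, the Frobenius number $F(a)$ is the largest integer outside the semigroup $\Z_{\ge0}a_1+\dots+\Z_{\ge0}a_n$. Fix $0\le\alpha<1$. Let $Q_N$ be the set of such vectors with $\alpha N<a_j\le N$, and let $P_N$ be the uniform distribution on $Q_N$. Put
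$$L=N^{1/m},\qquad X=L^n=N^{n/(n-1)}.$$

For $n=3$ and $\alpha=0$, Shchur, Sinai and Ustinov~\cite{SSU}, completing an argument of Bourgain and Sinai~\cite{BS}, proved that $F(a)/X$ has a limiting distribution. Ustinov~\cite{U} found the limiting density of $F(a)/\sqrt{a_1a_2a_3}$ in elementary functions and obtained a power rate of convergence. The case of arbitrary $n$ was settled by Marklof~\cite{M}.

\begin{Th}[Marklof]\label{T1}
As $N\to\infty$, the distribution of the pair $\bigl(a/N,\ F(a)/(a_1\cdots a_n)^{1/m}\bigr)$ converges weakly to the product of the uniform distribution on $(\alpha,1]^n$ and a probability measure $\nu$ on $[1,\infty)$. Here $\nu$ is the law of the covering radius of the standard simplex with respect to a random unimodular lattice in $\R^m$.
\end{Th}

Let $\psi$ be the density of $(x_1\cdots x_n)^{1/m}$ for $x$ uniform in $(\alpha,1]^n$. It is continuous, has bounded variation and vanishes outside $(0,1)$. By Theorem~\ref{T1} the limiting density of $F(a)/X$ is
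\begin{equation}\label{phi}
\varphi(x)=\int\psi(x/t)\,\frac{d\nu(t)}t .
\end{equation}
Li~\cite{Li} proved Theorem~\ref{T1} with a power rate, and Str\"ombergsson~\cite{St} found the tail of $\nu$. For thinner ensembles see~\cite{U,EMSS,BKL}.

\medskip
All these results concern the size of $F(a)$. We know of no earlier asymptotic result on the probabilities $P_N\{F(a)=g\}$, or even on the probability that $F(a)$ is even. Our main result determines these probabilities up to a power-saving error in total variation.

\begin{Th}\label{T2}
For every $n\ge3$ there are $\delta>0$, a decomposition $\nu=\sum_\tau\nu_\tau$ into at most countably many positive measures, and Euler products $\Sg_\tau(g)$ with the following property. Define $\varphi_\tau$ by~\eqref{phi} with $\nu_\tau$ in place of $\nu$, and put
$$M_N(g)=\sum_\tau\Sg_\tau(g)\,\varphi_\tau(g/X).$$
Then
$$\sum_{g\in\Z}\Bigl|P_N\{F(a)=g\}-\frac{M_N(g)}X\Bigr|=O_{n,\alpha}(N^{-\delta}).$$
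The functions $\Sg_\tau$ are uniform limits of periodic functions, have mean value $1$, and lie between two positive constants depending only on $n$. For $n=3$ there is a single term, $M_N(g)=\Sg(g)\varphi(g/N^{3/2})$, and
\begin{multline}\label{S3}
\Sg(g)=\zeta(2)\zeta(3)\prod_{p\mid g}\Bigl(1-\frac4{p^2}+\frac2{p^3}\Bigr)\\
\times\prod_{p\nmid g}\Bigl(1-\frac1{p^2}+\frac1{p^3}-\frac1{p^4}
+\Bigl(1-\frac1{p^3}\Bigr)\sum_{j\ge1,\ p^j\mid g+1}\frac1{p^{2j}}\Bigr).
\end{multline}
\end{Th}

Summing over $g\le xX$ we recover the limit theorem for $F(a)/X$. But now one may sum over any set of integers.

\begin{Cor}\label{C1}
For every $n\ge3$ there is $C_n>0$ such that
$$P_N\{F(a)\text{ is prime}\}\sim C_n/\log X.$$
For $n=3$ and every prime $p$,
$$P_N\{p\mid F(a)\}\to\pi_p=\frac{p(p^3-4p+2)}{(p^2-1)(p^3-1)},
\qquad C_3=\prod_p\frac{1-\pi_p}{1-1/p}.$$
In particular, $F(a_1,a_2,a_3)$ is odd with limiting probability $17/21$.
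\end{Cor}

Theorem~\ref{T2} allows a sparse set of exceptional values $g$. In higher dimensions we can treat every $g$.

\begin{Th}\label{T3}
{\rm(a)} If $n\ge6$, then, uniformly in $g\in\Z$,
$$X\cdot P_N\{F(a)=g\}\ge M_N(g)-o(1).$$
{\rm(b)} If $n\ge33$, $\alpha>0$ and $x>0$ is fixed, then, uniformly in $g\le xX$,
$$X\cdot P_N\{F(a)=g\}=M_N(g)+o(1).$$
\end{Th}

In Section~\ref{Sec2} we write $F(a)$ locally as a determinant whose columns run independently over affine hyperplanes. We then deduce the theorems from three propositions about such determinants. The propositions are proved in Section~\ref{Sec3}.

\section{The local distribution of $F(a)$}\label{Sec2}

Throughout, $C$ denotes constants depending only on $n$, and $e(x)=e^{2\pi ix}$. Inequalities between vectors are understood coordinatewise.

For a real $m\times n$ matrix $W$ with columns $w_1,\dots,w_n$, define $a=a(W)$ by $a\cdot b=\det\binom Wb$ for all rows $b$. Call an integer matrix $W$ \emph{primitive} if $a(W)$ is a primitive vector. Its rows then form a basis of $\{x\in\Z^n:a\cdot x=0\}$. Primitive matrices have density
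$$\kappa=\prod_p\kappa_p,\qquad\kappa_p=\prod_{j=2}^n(1-p^{-j}).$$

Let $c=(c^1,\dots,c^n)$ be a tuple of rows in $\Z^m$ with $c^1=0$. Put
$$b_j=c^jw_j,\qquad f_c(W)=a(W)\cdot b,\qquad\Phi_c(W)=f_c(W)-\sum_ja_j(W).$$
When $a(W)>0$, call $c$ \emph{admissible} for $W$ if $c^iw_j<b_j$ for all $i\ne j$ and no $y\in\Z^m$ satisfies $yW<b$. Call $c$ \emph{regular} if any three of the rows $\ell_j=(-c^j,1)$ are linearly independent modulo every prime.

Part (i) of the next lemma is the description of $F$ by maximal lattice-free simplices, due to Scarf and Shallcross~\cite{SS}; see also Kannan~\cite{Kan}.

\begin{Le}\label{L1}
{\rm(i)} Every integer $W$ with $a(W)>0$ has an admissible tuple. If $W$ is primitive, then $F(a(W))$ is the maximum of $\Phi_c(W)$ over admissible $c$.

{\rm(ii)} Admissible tuples are regular.

{\rm(iii)} Different tuples give different polynomials $f_c$.
\end{Le}

\begin{proof}
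(i) Call $b\in\Z^n$ free if no point of $\Z^mW$ is $<b$. A large simplex $\{x\in a^\perp:x<b\}$ contains a lattice point, so there is a free $b$ with the largest $a\cdot b$. Increasing $b_i$ by one destroys freeness. Hence there is a lattice point $x^i$ with $x^i_i=b_i$ and $x^i_j<b_j$ for $j\ne i$. Translate so that $x^1=0$ and write $x^i=c^iW$. Then $c$ is admissible. For primitive $W$, a vector $b$ is free exactly when $a\cdot b$ is not a combination of the $a_j$ with positive integer coefficients. The largest such number is $F(a)+\sum a_j$.

(ii) Every non-trivial convex combination of three of the points $c^iW$ is $<b$. So these points form a triangle with no other lattice points. Two of its edges are then a basis of a primitive sublattice, which gives regularity.

(iii) If $c^j\ne c'^j$, take independent $w_2,\dots,w_n$ with $(c^j-c'^j)w_j\ne0$, and take $w_1=w_j$. Only $a_1$ and $a_j$ are non-zero, and $f_c-f_{c'}=a_j(c^j-c'^j)w_j\ne0$.
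\end{proof}

Let $\Omega$ be the set of $W$ with $\alpha<a_j(W)\le1$ whose rows are Minkowski reduced, with no condition on their signs. We use the standard facts of reduction theory (see~\cite[Ch.~12]{Ca}). Reduction is defined by finitely many homogeneous quadratic inequalities, and the product of the lengths of reduced rows is $\ll|a(W)|$. Each $a\in Q_N$ comes from at least $2^{n-2}$ and at most $O(1)$ integer matrices in $L\Omega$. The number is exactly $2^{n-2}$ if one of these matrices satisfies the inequalities strictly.

For $2\le T\le L$ put $\Omega_T=\{W\in\Omega:|W|\le T,\ a_j(W)\ge1/T\}$. A matrix in $L\Omega$ with $|W|>TL$ has a row of length at most $Y\ll LT^{-1/(n-2)}$. A primitive row $x$ of this size is orthogonal to $O(N^{n-1}/|x|)$ vectors of $Q_N$. Summing over $x$ gives $O(N^{n-1}Y^{n-1})$. Therefore
\begin{equation}\label{tail}
\#\{\text{primitive }W\in L(\Omega\setminus\Omega_T)\}\ll L^{nm}/T .
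\end{equation}
Letting $N\to\infty$ in bounded parts of $\Omega$, we get $\vol(\Omega\setminus\Omega_T)\ll1/T$. Comparison with $\#Q_N=(1-\alpha)^nN^n/\zeta(n)+O(N^{n-1})$ then gives
\begin{equation}\label{norm}
2^{n-2}\,\#Q_N=\kappa\vol(\Omega)L^{nm}\bigl(1+O(1/N)\bigr).
\end{equation}

Let $W\in\Omega_T$. The inradius and the diameter of the simplex $\{x\in a^\perp:x\le b\}$ are within a factor $T^C$ of $a\cdot b$. For admissible $c$ this simplex contains $0$ and has no interior lattice point. Hence $|c|\le T^C$, and only vectors $|y|\le T^C$ matter for admissibility. Consider the $O(T^C)$ corresponding hypersurfaces $yw_j=0$ and $f_c=f_{c'}$, together with those bounding $\Omega$. We call them \emph{walls}. On a connected open subset of $\Omega_T$ missing the walls, one and the same admissible $c$ maximizes $f_c$. It exists by Lemma~\ref{L1}, because rational points are dense.

Write $f(W)$ for the maximum, and call the $\mathrm{SL}_m(\Z)$-orbit $\tau$ of the maximizing tuple the \emph{type} of $W$. Put $\rho=f/(a_1\cdots a_n)^{1/m}$. Both $\rho$ and $\tau$ depend only on the oriented lattice $\Z^mW$. Multiplication of the columns by numbers $t_j>0$ preserves $\rho$ and $\tau$, acts transitively on the vectors $a>0$, and multiplies both $dW$ and $da$ by $(t_1\cdots t_n)^m$. So under the normalized volume on $\Omega$ the vector $a$ is uniform and independent of $(\rho,\tau)$.

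Let $\nu_\tau$ be the distribution of $\rho$ on the set of matrices of type $\tau$. By Lemma~\ref{L1} and~\eqref{tail}, $\sum\nu_\tau$ is the measure $\nu$ of Theorem~\ref{T1}. The density of $f$ on the set of type $\tau$ is $\varphi_\tau$.

\medskip
Let $\E_*$ and $\Pr_*$ refer to $W$ uniformly distributed modulo the moduli involved. For regular $c$ and $(r,k)=1$ put
$$G(r/k)=\E_*\bigl[e(r\Phi_c/k)\bigm|(a_1,\dots,a_n,k)=1\bigr],$$
$$\Sg_c(g)=\sum_{k\ge1}\ \sideset{}{^*}\sum_{r\bmod k}G(r/k)e(-rg/k)=\prod_p\sigma_p(g).$$
Thus $\sigma_p$ is the $p$-adic density of $\Phi_c$ under the condition $p\nmid a$. The function $\Sg_c$ depends only on the type of $c$, and we denote it by $\Sg_\tau$.

\begin{Prop}\label{P1}
Uniformly in regular $c$ and in $g$,
$$\sum_kk^{1/2}\sideset{}{^*}\sum_{r\bmod k}|G(r/k)|\ll1,\qquad\Sg_c(g)\asymp1.$$
For $n=3$ only one type occurs, and $\Sg_\tau$ is given by~\eqref{S3}.
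\end{Prop}

For a smooth function $\omega\ge0$ with compact support in $\{f_c>0\}$, put
$$R(g)=L^{n-nm}\sum_{W\text{ primitive},\ \Phi_c(W)=g}\omega(W/L).$$
Let $J(x)$ be the density of the image of $\omega(W)\,dW$ under $f_c$.

\begin{Prop}\label{P2}
Let $c$ be regular, $T\ge2$ and $|c|\le T$. Suppose that $|W|\le T$, $a_j\ge1/T$ and $f_c\ge1/T$ on the support of $\omega$, and that the derivatives of $\omega$ of each order $i\ge0$ are $O_i(T^i)$. Then, for some $\delta_0=\delta_0(n)>0$,
$$\frac1X\sum_g\bigl|R(g)-\kappa\Sg_c(g)J(g/X)\bigr|\ll T^CL^{-\delta_0}.$$
\end{Prop}

\begin{Prop}\label{P3}
Fix a regular $c$ and a weight $\omega$. Uniformly in $g$,
\begin{align*}
R(g)&\ge\kappa\Sg_c(g)J(g/X)-o(1)&&\text{if }n\ge6,\\
R(g)&=\kappa\Sg_c(g)J(g/X)+o(1)&&\text{if }n\ge33.
\end{align*}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $T=L^\eta$ with small $\eta>0$, and cut the space of matrices into cubes of side $T^{-C}$. A hypersurface of bounded degree meets $O(Y^{nm-1})$ cubes of a grid with $Y$ cubes in each direction. So, if $C$ is large, the cubes that lie in $\Omega_T$ and miss the walls cover $\Omega$ up to volume $O(1/T)$. Give each of them a smooth weight $0\le\omega\le1$ supported in it and equal to $1$ outside a proportion $1/T$ of it. Attach to the cube its maximizing tuple $c$.

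By Lemma~\ref{L1}, summing over the cubes,
\begin{equation}\label{minor}
\begin{split}
L^{nm-n}\sum_\omega R(g)&\le2^{n-2}\#\{a\in Q_N:F(a)=g\},\\
\sum_\omega\Sg_c(g)J(g/X)&\le\vol(\Omega)M_N(g).
\end{split}
\end{equation}
Sum the differences of the two sides over $g$. In the first line we get $O(L^{nm}/T)$, by~\eqref{tail} and the choice of the cubes. In the second line we get $O(X/T)$, since the $\Sg_c$ are bounded, $\varphi$ has bounded variation, and each $J$ has variation $O(T^C)$. Now apply Proposition~\ref{P2}, with a power of $T$ in place of $T$, to each of the $O(T^C)$ cubes. By~\eqref{norm} the total error is $O(T^{-1}+T^CL^{-\delta_0})$, which suffices for small $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By Proposition~\ref{P1} and the prime number theorem in progressions, for fixed $t\ge1$,
$$\frac1{tX}\sum_{p}\Sg_\tau(p)\,\psi\Bigl(\frac p{tX}\Bigr)\sim\frac{C_\tau}{\log X},$$
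where $C_\tau\asymp1$ is the product of the means of $\sigma_p$ over $\Z_p^\times$. The left side is $O(1/\log X)$ uniformly in $t$ and $\tau$. Dominated convergence gives $C_n=\sum_\tau C_\tau\nu_\tau(\R)$. For $n=3$, summation of Theorem~\ref{T2} over the multiples of $p$ gives $\pi_p=\sigma_p(0)/p$. The formulas now follow from~\eqref{S3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
For every $x>0$, the numbers $J(x)$ and $\vol(\Omega)\varphi_\tau(x)$ are integrals of the forms $dW/df_c$ over the level sets $f_c=x$. A subset of such a level set is null if the cone it generates is null. The walls are cones, apart from those of the form $a_j=\mathrm{const}$. On the level set the latter imply $a_j^n=\mathrm{const}\cdot f_c^m$, which is a non-trivial equation because $a_j$ does not involve $w_j$. So the walls are null on every level set.

(a) Take finite sums of smooth weights, each supported in an open subset of $\Omega$ with a constant maximizing tuple, and let these sums increase to $1$ off the walls. Then $\sum_\omega J$ increases pointwise to $\vol(\Omega)\varphi$. The limit is continuous and vanishes at $0$ and at infinity, so the convergence is uniform by Dini's theorem. It remains to use~\eqref{norm}, \eqref{minor}, Proposition~\ref{P3} and the bound $\Sg_c\ll1$.

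(b) Let $W\in L\Omega$ be primitive with $F(a(W))\le xX$. The proof of Lemma~\ref{L1} shows that the lattice translates of the simplex with $a\cdot b=f(W)$ cover $a^\perp$. Comparing volumes, we get $f(W/L)\gg1$. Since $\alpha>0$, the simplex has diameter $O(L)$. So all successive minima are $O(L)$, and $W/L\in\Omega_T$ for a fixed $T$.

Let $K_c$ be the closure of the set of all such points $W/L$ at which $c$ is maximizing. There are finitely many non-empty $K_c$, they are compact in $\{f_c>0\}$, and $c$ is the unique maximizing tuple on $K_c$ off the walls. Let smooth weights decrease to the indicators of the $K_c$. For each type, the positive part of $\sum_{c\in\tau}J-\vol(\Omega)\varphi_\tau$ decreases to $0$, uniformly by Dini's theorem. Proposition~\ref{P3} and~\eqref{norm} now give the upper bound matching (a).
\end{proof}

\section{Statistical properties of determinants}\label{Sec3}

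Fix a regular $c$ with $|c|\le T$ and write $\Phi=\Phi_c$. Put
$$u_j=\binom{w_j}{c^jw_j-1},\quad H_j=\{u\in\Z^n:\ell_ju=-1\},\quad V_j=\{u\in\Z^n:\ell_ju=0\}.$$
Then $u_j$ runs over $H_j$, and $\Phi=\det(u_1,\dots,u_n)$. We write $\Phi=zu_1$, where $z$ is the row of cofactors, and let $B\in\Z^m$ be the vector of coefficients of $w_1$ in $\Phi$. The last entry of $z$ is $a_1$. Also $k\mid B$ if and only if $z$ is a multiple of $\ell_1$ modulo $k$.

The symbols $\Pr$ and $\E$ refer to a uniform integer matrix with $|W|\le TL$. We write $Y\lesssim Y'$ for $Y\ll_\varepsilon T^CL^\varepsilon Y'$. In estimates for $\E_*$ and $\Pr_*$, the factor $L^\varepsilon$ is replaced by the $\varepsilon$-th power of the modulus. The divisor bound is used without comment. The \emph{content} of a vector is the gcd of its entries, and the content of a system of vectors is the gcd of its maximal minors.

The next lemma is a simple form of the sieve of Ekedahl and Poonen~\cite{Po}.

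\begin{Le}\label{L2}
Let $f,f'$ be non-zero integer polynomials in the entries of $W$, of degree at most one in each entry, with coefficients $O(T^C)$.

{\rm(i)} $\Pr(d\mid f)\lesssim1/\min(d,L)$ for $d\le L^C$.

{\rm(ii)} If $f,f'$ are coprime over $\mathbb Q$ and $1\le Y\le L$, then $\Pr\bigl((f,f')>Y\bigr)\lesssim Y^{-\beta}$, where $\beta=\beta(n)\in(0,1)$.
\end{Le}

\begin{proof}
Use induction on the number of variables; constants are trivial. Write $f=f_0+xf_1$ with $f_1\ne0$. Then
$$\Pr(d\mid f)\ll\frac1L+\sum_{t\mid d}\frac td\Pr(t\mid f_1),$$
which gives (i).

In (ii), the factors of $f$ satisfy the same hypotheses, so we may take $f$ irreducible. Write $f'=f_0'+xf_1'$. The polynomial $f_0f_1'-f_1f_0'$ is non-zero, does not involve $x$, and its values are divisible by $(f,f')$. By induction we may assume that its value is non-zero and that $(f_0,f_1)\le Y^{1/2}$. This value has $\lesssim1$ divisors $d>Y$. For each of them the proportion of $x$ with $d\mid f$ is $O(Y^{-1/2})$.
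\end{proof}

To check coprimality we use the following observation. Consider a determinant whose columns are distinct $u_i$ and at most one fixed non-zero vector, and let $u_j$ be one of its columns. Then
\begin{equation}\label{cop}
\text{it has no non-constant factor independent of }u_j .
\end{equation}
Indeed, $H_j$ spans the whole space, so the other $n-1$ columns would be dependent wherever such a factor vanishes. But a linear subspace of dimension at most $n-2$ meets the hyperplane $\ell_iu=-1$ in codimension at least $2$. So these columns are dependent only in codimension at least $2$. In particular, $\Phi$ and $a_1$ are coprime.

The next lemma uses the differencing familiar from Davenport's work on forms~\cite{D}.

\begin{Le}\label{L3}
Let $(r,k)=1$, $|\theta-r/k|\le k^{-2}$ and $\Delta\ge1/L$. Then
$$\Pr(\|\theta B\|\le\Delta)\lesssim(\Delta L)^2\Bigl(\frac1k+\frac1L+\frac kX\Bigr)^2,$$
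where $\|\cdot\|$ is the distance to the nearest integer point. Also $\Pr_*(k\mid B)\lesssim k^{-2}$.
\end{Le}

\begin{proof}
Read indices modulo $n$. By regularity, the lattices $V_{j-1}\cap V_j$ have rank $n-2$ and are pairwise distinct. Together they span $\mathbb Q^n$, since the planes $\langle\ell_{j-1},\ell_j\rangle$ have zero intersection. So any $i$ of them span a space of dimension at least $i$. By Rado's theorem~\cite{R} this condition allows us to choose linearly independent $y_j\in V_{j-1}\cap V_j$ from given bases of these lattices. In particular we can have $|y_j|\lesssim1$. Then $y_j,y_{j+1}\in V_j$ and
\begin{equation}\label{cyc}
\det\bigl(s_jy_j+t_jy_{j+1}\bigr)_{j\le n}=D_0(s_1\cdots s_n\pm t_1\cdots t_n),\qquad0<|D_0|\lesssim1 .
\end{equation}

The vector $B$ is affine in each of $u_2,\dots,u_n$. Average $u_j$ over translates of the grid $\{s_jy_j+t_jy_{j+1}:0\le s_j,t_j<L\}$. In each translate subtract one solution from all the others. This replaces $B$ by its linear part in $u_j$ and doubles $\Delta$. Do this for $j=2,\dots,n$, and evaluate the resulting coefficient vector in the directions $y_1$ and $y_2$. By~\eqref{cyc}, our probability is $\lesssim$ the square of the proportion of $|s_2|,\dots,|s_n|<L$ with
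$$\|\theta D_0s_2\cdots s_n\|\lesssim\Delta .$$
Zero products contribute $O(1/L)$. The others contribute $\lesssim L^{-m}(L^m/k+1)(k\Delta+1)$, as one sees by cutting the range of the product into intervals of length $k/2$. This proves the first bound. For the second take $L=k$, $\theta=1/k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
The sums $G$ factor by the Chinese remainder theorem. First let $k=p$ and $n\ge4$.

If $u_2,\dots,u_{n-1}$ are independent modulo $p$, then $u_n$ lies in their span with probability $p^{-2}$, unless $\ell_n$ vanishes on all of them. The latter has probability at most $1/p$. An earlier dependence has probability $O(p^{-3})$. So $\Pr_*(p\mid z)=p^{-2}+O(p^{-3})$. If $p\mid B$ but $p\nmid z$, then $\ell_1u_j\equiv0$ for all $j\ge2$, which has probability $p^{1-n}$. Averaging over $u_1$ first, we get $\E_*e(r\Phi/p)=p^{-2}+O(p^{-3})$. The matrices with $p\mid a$ have $p\mid\Phi$ and contribute $1-\kappa_p=p^{-2}+O(p^{-3})$. Hence $G(r/p)\ll p^{-3}$.

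Now let $k=p^i$ with $i\ge2$ and $n\ge3$, and put $l=\lfloor i/2\rfloor$. Shifting $W$ by multiples of $p^{i-l}$, we see that only critical points of $\Phi$ modulo $p^l$ contribute. At such a point the row of cofactors of $u_j$ is $\lambda_j\ell_j$. Multiplication by $u_j$ gives $\lambda_j=-\Phi$, and the last entry gives $\lambda_j=a_j$. As $p\nmid a$, the determinant $\Phi$ is a unit. The inverse of $(u_1,\dots,u_n)$ therefore has rows $-\ell_j$. So there is at most one critical class, and $G(r/p^i)\ll p^{-nml}\le p^{-6l}$.

These bounds, with the case $n=3$, $k=p$ computed below, prove the first assertion. They also give $\sigma_p=1+O(p^{-2})$. For small $p$, choose independent $w_2,\dots,w_n$ modulo $p$ with $(c^2-c^1)w_2\equiv0$. Then $p\nmid a_1$ and $\ell_1u_2\equiv-1$, so $p\nmid B$. Thus $\Phi$ is uniform in $\Z_p$ as $w_1$ varies, and $\sigma_p\ge p^{-nm}$. Hence $\Sg_c\asymp1$.

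Let $n=3$. The matrix with rows $\ell_i$ is unimodular, and
$$(\ell_iu_j)=\begin{pmatrix}-1&x&y\\u&-1&v\\s&t&-1\end{pmatrix},$$
where the six entries may serve as coordinates in place of $W$. (This is a row-factorization matrix in the sense of~\cite{Mo}.) For admissible $c$ the matrix $(b_j-c^iw_j)$ has zero diagonal and positive entries elsewhere. Its determinant $\det(\ell_i)f_c$ is therefore positive, and so is $f_c$. Hence $\det(\ell_i)=1$, there is only one type, and
\begin{equation}\label{cubic}
\Phi=xvs+yut+xu+ys+vt-1 .
\end{equation}

Modulo $p$ the last two columns are dependent with probability $(p-1)/p^3$. Otherwise $p\mid B$ means $x\equiv y\equiv0$ and $vt\not\equiv1$. So
$$\E_*e(r\Phi/p)=\frac{p-1}{p^3}+\frac{p\,e(-r/p)-(p-1)}{p^4}.$$
Modulo $p^i$, $i\ge2$, only the class in which all six variables are divisible by $p$ contributes. After dividing them by $p$ we have
$$\Phi=-1+p^2\bigl(x(u+pvs)+y(s+put)+vt\bigr),$$
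and $(u,s)\mapsto(u+pvs,s+put)$ preserves the measure. Subtracting $1-\kappa_p$ when $i=1$, we obtain
$$\kappa_pG(r/p^i)=p^{-3i}e(-r/p^i)-\mathbf 1_{i=1}\,(3p^{-3}-p^{-4}-p^{-5}).$$
Let $\mathfrak c_k$ denote the Ramanujan sum. Formula~\eqref{S3} now follows from the identity
$$\sum_{i\ge0}p^{-3i}\mathfrak c_{p^i}(g+1)=(1-p^{-3})\sum_{j\ge0,\ p^j\mid g+1}p^{-2j}.\qedhere$$
\end{proof}

For squarefree $d$ put $G_d(r/k)=\E_*[\mathbf 1_{d\mid a}\,e(r\Phi/k)]$, so that $\kappa G=\sum_d\mu(d)G_d$. We have just seen that $G(r/k)\lesssim k^{-2}$, and Lemma~\ref{L3} gives $G_1(r/k)\lesssim k^{-2}$. Writing $\mathbf 1_{p\mid a}=1-\mathbf 1_{p\nmid a}$ for $p\mid(d,k)$, we get
\begin{equation}\label{Gd}
G_d(r/k)\lesssim k^{-2}\bigl(d/(d,k)\bigr)^{-2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P2}]
By Euler's identity $|\nabla f_c|\ge T^{-C}$ on the support of $\omega$. So $J$ is smooth, with $i$-th derivative $O_i(T^{C(i+1)})$. We may assume that $T$ is at most a small power of $L$, since otherwise the assertion is trivial. Put $Q=L^{\beta/10}$ and $D=Q^{1/(n+11)}$.

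Replace the indicator of primitivity by $\chi=\sum_{d\mid a,\,d\le D}\mu(d)$, and discard the $W$ for which $z$ has content greater than $L^{1/2}$. The contents of $a$ and $z$ divide $(\Phi,a_1)$. By Lemma~\ref{L2}, these changes alter $R/X$ by $\lesssim D^{-\beta}$ in $\ell^1$. Put
$$S(\theta)=L^{-nm}\sum_{W\text{ retained}}\chi(W)\,\omega(W/L)\,e(\theta\Phi).$$
Let $\mathfrak M(Y)$ be the set of $\theta\in\R/\Z$ within $Y/X$ of a fraction with denominator at most $Y$. Its measure is $O(Y^3/X)$.

Apply Poisson summation to $w_1$ in residue classes modulo $d$. The term of index $d$ is negligible unless $\|d\theta B\|\le\Delta$, where $\Delta=DTL^{\varepsilon-1}$. If $D\le Y\le L$ and $\theta\notin\mathfrak M(Y)$, Dirichlet's theorem gives an approximation to $d\theta$ with $Y/D<k\le DX/Y$. Lemma~\ref{L3} then yields
\begin{equation}\label{sup}
|S(\theta)|\lesssim D^5Y^{-2}.
\end{equation}

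For fixed $u_2,\dots,u_n$, the Fej\'er kernel shows that the set of $\theta$ with $\|d\theta B\|\le\Delta$ has measure
$$\ll\Delta^m\,\#\{y\in\Z^m:|y|\le1/\Delta,\ B\cdot y=0\}.$$
These $y$ correspond to vectors of length $\lesssim L$ in the lattice $\Z^n\cap z^\perp$. For retained matrices in the support, this lattice has covolume $\gtrsim L^{m-1/2}$ and contains $m$ independent vectors of length $\lesssim L$. So there are $\lesssim L^{1/2}$ such $y$, and
$$\int_0^1|S|\,d\theta\lesssim D^nL^{1/2-m}.$$
Combine this with~\eqref{sup} outside $\mathfrak M(L)$, and use~\eqref{sup} on the dyadic pieces $\mathfrak M(2Y)\setminus\mathfrak M(Y)$. We obtain
$$\int_{\theta\notin\mathfrak M(Q)}|S|^2\,d\theta\lesssim\frac{D^{n+10}}{QX}=\frac1{DX}.$$

On $\mathfrak M(Q)$ write $\theta=r/k+t$. Restore the discarded matrices by Lemma~\ref{L2}, and split $W$ into classes modulo $dk$. This gives
$$\Bigl|S(\theta)-I(t)\sum_{d\le D}\mu(d)G_d(r/k)\Bigr|\lesssim L^{-\beta/2},\qquad I(t)=\int J(x)e(tXx)\,dx .$$
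By~\eqref{Gd} and the trivial bound $|G_d|\lesssim d^{-2}$, the sum over $d$ differs from $\kappa G(r/k)$ by $\lesssim\min(k^{-2},D^{-1})$. The squares of these differences add up to $\lesssim1/D$. Moreover $\int|I|^2\,dt\lesssim1/X$, and $I(t)$ is negligible for $|t|>Q/X$.

Let $\Sg'$ be the part of the series $\Sg_c$ with $k\le Q$. By Poisson summation, the Fourier series of the sequence $\kappa\Sg'(g)J(g/X)/X$ equals $\kappa G(r/k)I(t)$ on $\mathfrak M(Q)$ and $0$ elsewhere, up to negligible errors. By Parseval's identity, the squared $\ell^2$ distance between this sequence and the modified $R/X$ is $\lesssim1/(DX)$. Both are supported on $\lesssim X$ integers. Cauchy's inequality and the bound $\Sg_c-\Sg'\ll Q^{-1/2}$ finish the proof.
\end{proof}

For a single $g$ we use Kloosterman sums, as is classical for $2\times2$ determinants (compare~\cite[\S3]{SSU}). We need two known results. The first is Estermann's form of Weil's bound~\cite{E}:
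$$\sideset{}{^*}\sum_{r\bmod k}e\Bigl(\frac{sr+t\bar r}k\Bigr)\ll k^{1/2+\varepsilon}(s,t,k)^{1/2}.$$
The second, needed only for $n\ge33$, is Katznelson's estimate~\cite{Kat}: there are $O(L^{sr}\log L)$ integer $s\times s$ matrices of rank $r<s$ with entries $O(L)$.

\begin{proof}[Proof of Proposition~\ref{P3}]
Now $T$ is a constant. We may assume that $g\asymp X$, since otherwise $R(g)$ and $J(g/X)$ vanish.

\medskip
\emph{Step 1. Coordinates.} At a point of the support, the vectors $u_j^0=\binom{w_j}{c^jw_j}$ form a basis of $\R^n$. If the $\ell_j$ are dependent, take a primitive $y\in\Z^n$ annihilated by all of them. Otherwise take $y$ annihilated by $\ell_2,\dots,\ell_n$. Then $\ell_1y\ne0$, so $y$ is not proportional to $u_1^0$. In both cases, after renumbering, $\ell_jy=0$ for $j\ge2$ and $y$ has a non-zero coordinate along $u_2^0$. By a partition of unity we may assume that this holds on the whole support.

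Complete $y$ to a suitably oriented basis of $\Z^n$, and write $u_j=(x_j,\bar u_j)$ in this basis. Bars denote images in $\Z^n/\Z y=\Z^m$. Put
$$A=(\bar u_1,\bar u_3,\dots,\bar u_n),\quad x=(x_1,x_3,\dots,x_n),\quad b=\bar u_2,\quad v=x_2 .$$
Then
$$\Phi=qv+xMb,\qquad q=-\det A,\quad M=\adj A,$$
and $|q|\asymp L^m$ on the support. Let $\gamma$ be the gcd of the entries of $M$. It divides $q$.

Call $(A,x_1)$ a \emph{frame}. Only frames occurring in the support are considered; there are $O(L^{nm-2m+1})$ of them. For a fixed frame, $v,x_3,\dots,x_n$ are free and $b$ runs over $\bar H_2$. We shall choose a set $\mathcal A$ of frames and evaluate its contribution to $R(g)$.

On solutions of $\Phi=g$, primitivity is detected by $\sum_{d\mid g}\mu(d)\mathbf 1_{d\mid a}$. We use weights $\chi$ of two kinds. The first is $\mathbf 1_{d\mid a}$ with squarefree $d\le L^{1/10}$. The second is $\mathbf 1_{d'\mid a_2}$ with any $d'\mid g$, and in this case we put $d=1$. In both cases $\chi$ has period $d$ in $u_2$. For a fixed frame and fixed $v$, it is a combination of additive characters of $(x,b)$ with coefficients of total size at most $d^C$. For the second kind this holds because $a_2$ is affine in $x$.

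Let $\omega^*$ be the value of $\omega(W/L)$ at the real root $v$ of $\Phi=g$. It is smooth on the scale $L$ in the other variables. We have
$$\sum_v\chi\,\omega(W/L)\,\mathbf 1_{\Phi=g}=\omega^*\sum_{v\bmod d}\chi\,\mathbf 1_{dq\mid\Phi-g}.$$
Hence $L^{n-nm}$ times the weighted number of solutions with frame in $\mathcal A$ is $\sum_kZ_k$, where
$$Z_k=L^{n-nm}\sum_{\mathcal A}\ \sum_{x_3,\dots,x_n,\,b}\frac{\omega^*}{|q|}\,\E_v\bigl[\chi\,\mathfrak c_k(\Phi-g)\bigr].$$
Here $\E_v$ is the mean over $v\in\Z$. It vanishes unless $k\mid dq$. In Steps 2--4 we find $\mathcal A$ and $\beta_1\in(0,1)$ such that, for $1\le K\le L^{1/2}$,
\begin{equation}\label{goal}
\Pr(\text{frame}\notin\mathcal A)\lesssim L^{-\beta_1},\qquad\sum_{k>K}|Z_k|\lesssim d^C(K^{-1/2}+L^{-\beta_1}).
\end{equation}

\medskip
\emph{Step 2. Large moduli.} Let $N_1(k)$ count the elements of $\Z^mA^{-1}/\Z^m$ of order at most $k$ lying within $1/L$ of the line $\R\bar\ell_2$ modulo $\Z^m$. Define $N_2(k)$ in the same way for $A^{-1}\Z^m/\Z^m$ and the first coordinate axis. Both lattices have minimum $\gg1/L$, so $N_1,N_2\ll L$. We claim that
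\begin{equation}\label{weil}
|Z_k|\lesssim d^C\,\E\bigl[\mathbf 1_{\mathcal A}\mathbf 1_{k\mid dq}\,\gamma\,(g,q)^{1/2}k^{-1/2}N_1(k)N_2(k)\bigr].
\end{equation}
The image of $M$ modulo $k$ has order $k_0\ge k/\gamma$. For $(r,k)=1$, orthogonality gives
$$e\Bigl(\frac{rxMb}k\Bigr)=\frac1{k_0}\sum_{x_0,b_0}e\Bigl(\frac{-\bar rx_0Mb_0+x_0Mb+xMb_0}k\Bigr),$$
where $x_0,b_0$ run over $(\Z/k\Z)^m$ modulo the left and right kernels of $M$. Insert this into $\mathfrak c_k(\Phi-g)$. The sum over $r$ is a Kloosterman sum, and is $\lesssim k^{1/2}(qv-g,k)^{1/2}\le(kd\,(g,q))^{1/2}$.

Since $k\mid dq$, the frequencies $x_0M/k$ and $Mb_0/k$, multiplied by $d$, belong to the $k$-torsion subgroups of the two groups above. For each character occurring in $\chi$, the sum over $x,b$ is negligible unless these multiples lie within $dL^{\varepsilon-1}$ of certain translates of the two lines. Cover these neighbourhoods by tubes of radius $1/(2L)$ and take differences in each tube. This leaves $\lesssim d^CN_1(k)N_2(k)$ pairs of frequencies. For each pair the sum over $x,b$ is $O(L^{2m-2})$. This proves~\eqref{weil}.

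\medskip
\emph{Step 3. Choice of $\mathcal A$ for $n\ge6$.} For $j\ge3$ let $y'$ run over a basis of $\bar V_2\cap\bar V_j$. The shift $\bar u_j\mapsto\bar u_j+sy'$ changes $q$ into $q+sq'$. The polynomial $q'$ is non-zero, because the remaining columns can be chosen successively outside any proper subspace. It does not involve $u_j$, so it is coprime to $q$ by~\eqref{cop}. Let $\mathcal A$ consist of the frames with
$$(g,q)\le L^{0.01},\qquad(q,q')\le L^{0.01}\text{ for all }q',\qquad N_i(L^{4.04})\le L^{0.06}\ \ (i=1,2).$$
On $\mathcal A$ we have $\gamma\le L^{0.01}$. Apply~\eqref{weil}, using $N_i\ll L$ when $k>L^{4.04}$. We get
$$\sum_{k>L^{1/2}}|Z_k|\lesssim d^CL^{-0.005}.$$

By Lemma~\ref{L2}, the first two conditions fail with probability at most a negative power of $L$. We show that, on the frames satisfying the second condition, $N_i(L^{4.04})$ has mean $\lesssim L^{0.05}$. Markov's inequality then gives the first part of~\eqref{goal}.

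An element counted by $N_1$ is represented by $h=h_0A^{-1}=\theta\bar\ell_2+O(1/L)$ with $|\theta|\le1$. Thus $h_0=\theta\bar\ell_2A+O(1)$ lies in a set of $O(L)$ integer vectors depending only on $\bar\ell_2A$. The number of elements on the line itself is bounded by the content of $\bar\ell_2A$. This content is $O(L)$ and divides $(\ell_2u_3,\ell_2u_4)$, so its mean is $\lesssim1$.

For an element off the line, $t=q\,hy'=-h_0My'$ is non-zero for some $y'$, since these vectors span $\bar V_2\otimes\mathbb Q$. The corresponding shift preserves $\bar\ell_2A$, $My'$ and $(q,q')$. If $h$ has order at most $L^{4.04}$, then $t$ and $q$ have a common divisor $\gg L^{m-4.04}\ge L^{0.96}$. For fixed $h_0$ there are $\lesssim1$ divisors of $t$. Each divisor of this size divides $q+sq'$ for a proportion $O(L^{-0.95})$ of the shifts $s$. Summation over $h_0$ gives the bound for $N_1$.

For $N_2$ write $h=A^{-1}h_0$, where $h_0=\theta\bar u_1+O(1)$. The number of elements on the axis is bounded by the content of $\bar u_1$. Its mean is $O(1)$, because $\Pr(t\mid\bar u_1)\ll t^{1-m}$ for $t\ll L$. Off the axis, take for $t$ a non-zero coordinate of $qh$ corresponding to a column $j\ge3$. By Cramer's rule it does not involve that column, and the same argument applies.

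\medskip
\emph{Step 4. Moderate moduli.} In this step $z$ and $B$ refer to the second column. Call a character $h\in k^{-1}\Z^n/\Z^n$ \emph{$j$-exceptional} if its restriction to $V_j$, in a fixed basis, is non-zero modulo $1$ and has size at most $dL^{\varepsilon-1}$. For $k\le L^{1/2}$ there are no such characters.

Let $\vartheta(k)$ be the supremum of the probability that some $j$-exceptional character is trivial on $n-2$ specified columns $u_i$, $i\ne j$. Here the columns are independent, each with probabilities $O(L^{-m})$ on a cube of side $O(L)$ in $H_i$, in any position. We claim that, for $k\le L^7$,
\begin{equation}\label{med}
|Z_k|\lesssim d^C\bigl((k,g)k^{-8/5}+k\,\vartheta(k)\bigr).
\end{equation}

Put $k'=k/(k,d)$ and fix all columns except $u_2$. Suppose that $k'\nmid B$. Then the characters $rdz/k$ are non-trivial on $V_2$ and trivial on the fixed columns. Unless one of them is $2$-exceptional, the sum over $v,b$ is negligible by Poisson summation. If $k'\mid B$, use $|\mathfrak c_k(\Phi-g)|\le d\,(k',\Phi-g)$. It remains to estimate the mean of
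$$\Theta=\mathbf 1_{k'\mid B}\cdot(k',\Phi-g).$$
If $k'\mid B$, then $z\equiv\lambda\ell_2$ and $\Phi\equiv-\lambda\pmod{k'}$. So $\Theta\le k$ is a function of $z$ modulo $k'$.

Majorize the distribution of the columns by a product of smooth weights. Replace the columns, one at a time, by columns uniform modulo $k'$. A character of $z$, viewed as a function of $u_j$, is a character trivial on the other $n-2$ columns. Unless it is $j$-exceptional, its two means differ negligibly. A uniform column is a mixture of translates of the smooth distribution, so the bound $\vartheta(k)$ applies at every stage. Therefore $\E\Theta\ll\E_*\Theta+k\,\vartheta(k)$, up to a negligible error.

Put $k_1=k'/(k',\lambda)$. Then $\Theta\le k_1(k',g)$. Since $zu_j=0$, the number $k_1$ divides $\ell_2u_j$ for all $j\ne2$, which has probability $k_1^{1-n}\le k_1^{-5}$. With Lemma~\ref{L3} this gives
\begin{equation}\label{padic}
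\E_*\Theta\lesssim(k',g)\sum_{k_1\mid k'}k_1\min(k'^{-2},k_1^{-5})\lesssim(k',g)k'^{-8/5}.
\end{equation}
This proves~\eqref{med}. Since $\sum_{k>K}(k,g)k^{-3/2}\lesssim K^{-1/2}$, the proof of~\eqref{goal} is complete.

\medskip
\emph{Step 5. The main term.} Take $K=L^{\beta_1/4}$, and let $D$ be a sufficiently small positive power of $L$. For $d\le D$ and $k\le K$, restore the frames outside $\mathcal A$, at a total cost $\lesssim K^2L^{-\beta_1}$. Split all variables into classes modulo $dk$. The integral of $L^{n-nm}\omega^*/|q|$ is $J(g/X)+O(1/L)$, so $\sum_{k\le K}Z_k$ becomes
$$J(g/X)\sum_{k\le K}\E_*\bigl[\mathbf 1_{d\mid a}\,\mathfrak c_k(\Phi-g)\bigr]+O(dK^3/L).$$
By~\eqref{padic} the last series converges absolutely to a number $\Sg^{(d)}$, with tail $\lesssim d^CK^{-1/2}$.

The number $\Sg^{(d)}$ is an Euler product. For $p\nmid g$ its factor is $\kappa_p\sigma_p(g)$. For $p\mid d$ its factor is the density of solutions with $p\mid a$, which is $O(p^{-1+\varepsilon})$ by~\eqref{Gd}. For the other $p\mid g$ its factor is the sum of this density and $\kappa_p\sigma_p(g)$. Hence
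$$\Sg^{(d)}\lesssim1/d,\qquad\sum_{d\mid g}\mu(d)\Sg^{(d)}=\kappa\Sg_c(g).$$

For a divisor $d'>D$ of $g$, majorize $\mathbf 1_{d'\mid a}$ by $\mathbf 1_{d'\mid a_2}$. Use~\eqref{goal} for $k>D^{1/4}$. For smaller $k$ use $|Z_k|\ll k\Pr(d'\mid a_2)$ and Lemma~\ref{L2}. Each $d'$ contributes $\lesssim D^{-1/8}$, and there are $\lesssim1$ of them.

We have shown that any set $\mathcal A$ satisfying~\eqref{goal} contributes $\kappa\Sg_c(g)J(g/X)+o(1)$ to $R(g)$. The contribution of the other frames is non-negative. This proves the assertion for $n\ge6$.

\medskip
\emph{Step 6. The case $n\ge33$.} We need a set $\mathcal A$ that satisfies~\eqref{goal} and omits few solutions. First we show that
\begin{equation}\label{exc}
\vartheta(k)\lesssim d^C(k^3L^{-n}+k^2L^{2-n})\qquad(k\le L^7).
\end{equation}
The restriction of a $j$-exceptional $h$ to $V_j$ is $\xi/k$, where $\xi$ is an integer vector with $0<|\xi|\le Y=kdL^{\varepsilon-1}$. Each $\xi$ comes from $k$ characters. Let $u_i$ vary in a coset of $V_i\cap V_j$, a lattice of rank $s=n-2$. The condition $hu_i\in\Z$ leaves $\lesssim d$ values for the linear form $\xi$. Its probability is therefore $\lesssim d\,\varrho_i(\xi)$, where $\varrho_i(\xi)$ is the proportion of vectors of length $O(L)$ in $V_i\cap V_j$ annihilated by $\xi$.

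For the $\xi$ that vanish on none of these $s$ lattices, use $\prod_i\varrho_i\le\sum_i\varrho_i^s$. Each restriction to $V_i\cap V_j$ comes from $O(Y)$ vectors $\xi$. The sum of $\varrho_i^s$ over the non-zero restrictions is at most the mean number of non-zero vectors of length $O(Y)$ in the kernel of a random $s\times s$ matrix. By Katznelson's estimate this is $\lesssim\sum_{r=1}^sY^rL^{-sr}\ll YL^{-s}$. There are $O(Y)$ other vectors $\xi$. By regularity each of them vanishes on only one of the lattices, so $\prod_i\varrho_i\ll L^{3-n}$. This proves~\eqref{exc}.

Next we show that, for $t\ll X$,
\begin{equation}\label{div}
\Pr(t\mid q)\lesssim\frac Lt,\qquad\Pr(t\mid\gamma)\lesssim\min\Bigl(\frac1t,\ \frac1{tL^3}+\frac{L^4}{t^4}\Bigr).
\end{equation}
Fix $m-s$ independent columns of $A$, and let $\pi:\Z^m\to\Z^s$ be the quotient by the integer points of their span. Let $\mathcal K\subset\R^s$ be the image of a centred cube of side $\asymp L$ containing all possible columns. A fibre of $\pi$ has $O(L^m/\vol\mathcal K)$ points in the cube. The next column $\bar u$ takes each value with probability $O(L^{1-m})$. So $\pi\bar u$ takes each value with probability $O(L/\vol\mathcal K)$. We claim that
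\begin{equation}\label{seq}
\Pr(0\ne\pi\bar u\in t\Z^s)\ll t^{-1}\min(t,L)^{2-s}.
\end{equation}
For $t\le L$ this holds because the image of $V_j$ in $(\Z/t\Z)^s$ has order at least $t^{s-1}$. Let $t>L$, and let $1/L_1\le\dots\le1/L_s$ be the successive minima of $\mathcal K$. Then $L_i\gg L$, and the number of non-zero points of $t\Z^s$ in $\mathcal K$ is
$$\ll\frac{L_1}t\prod_{i\ge2}\Bigl(1+\frac{L_i}t\Bigr)\ll\frac{\vol\mathcal K}{tL^{s-1}} .$$
This proves~\eqref{seq}.

The content of a system of columns is the product of the contents of their successive projections. Factor $t$ accordingly and apply~\eqref{seq}. We get $\Pr(t\mid q)\lesssim L/t$. We also get $\Pr(t\mid\gamma)\lesssim1/t$, since $\gamma$ divides the content of the first $m-1$ columns.

Now let $A'$ be the $4\times4$ matrix of projections of the last four columns modulo the others. If $t\mid\gamma$, then $t=t't''$, where $t'$ divides the content of the first $m-4$ columns and $t''\mid\adj A'$. By~\eqref{seq} the first event has probability $\lesssim t'^{-1}\min(t',L)^{-3}$, and the second has conditional probability $\lesssim1/t''$. This suffices when $t'\ge L$. For $t'<L$ it is enough to bound the conditional probability by $\lesssim L^4/t''^4$.

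If $t''\mid\adj A'$, the Smith form shows that the columns of $A'$ lie in a lattice $\Lambda$ with
$$\Z^4/\Lambda\cong\mathcal T=\Z/t_1\times\Z/t_2\times(\Z/t_3)^2,\qquad t_1\mid t_2\mid t_3,\quad t_1t_2t_3=t'' .$$
As $\Lambda$ has four independent points in $\mathcal K$, it has $O(\vol\mathcal K/|\mathcal T|)$ points there. So each $\Lambda$ has probability $O\bigl((L/|\mathcal T|)^4\bigr)$. There are at most $|\mathcal T|^4/|\mathrm{Aut}\,\mathcal T|$ such lattices, and
$$|\mathrm{Aut}\,\mathcal T|\gtrsim|\mathrm{End}\,\mathcal T|=t_1^7t_2^5t_3^4\ge t''^4 .$$
This proves~\eqref{div}.

Let $\mathcal A$ now consist of the frames with $\gamma\le L^{0.01}$, together with those for which $\gamma\mid g$ and $\gamma\le L^{7/3}$. It contains the set of Step~3, so the first part of~\eqref{goal} holds. By~\eqref{div},
$$\E[\mathbf 1_{\mathcal A}\gamma^2]\lesssim L^{4/3},\qquad\E\,(g,q)\lesssim L.$$
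Cauchy's inequality and~\eqref{weil} give
$$\sum_{k>L^{32/5}}|Z_k|\lesssim d^CL^{7/6+2-16/5}=d^CL^{-1/30}.$$
For smaller $k$ use~\eqref{med}. By~\eqref{exc},
$$\sum_{k\le L^{32/5}}k\,\vartheta(k)\lesssim d^CL^{32-n}\le d^C/L.$$
Thus~\eqref{goal} holds, and Step~5 applies.

It remains to bound the omitted solutions. For them $\gamma\mid g$ and $\gamma>L^{7/3}$. Fix the frame and drop the hyperplane conditions on $x$ and $b$. The congruence $xMb\equiv g\pmod q$ depends only on the classes of $x$ modulo $\Z^mA$ and of $b$ modulo $A\Z^m$. Each class has $O(1)$ representatives of length $O(L)$. At most $\gamma t$ classes $b$ have order $t$, and for each of them at most $|q|/t$ classes $x$ solve the congruence. So the frame has $\lesssim\gamma L^m$ solutions. By~\eqref{div}, the total contribution of the omitted frames to $R(g)$ is
$$\lesssim L^2\sum_{t\mid g,\ t>L^{7/3}}t\,\Pr(t\mid\gamma)\lesssim L^{-1}.\qedhere$$
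\end{proof}

\section{Concluding remarks}

It is natural to expect that Theorem~\ref{T3}(b) holds for all $n\ge3$. We have not proved this. For $6\le n\le32$ we have only the lower bound for every $g$. For $n=3,4,5$ we have only what follows from Theorem~\ref{T2}, namely
$$X\cdot P_N\{F(a)=g\}=M_N(g)+O(N^{-\delta/2})$$
for all but $O(XN^{-\delta/2})$ integers $g$.

We have not optimized $\delta$ or the number $33$. The restriction $n\ge6$ comes from Step~2, where Weil's bound saves $L^{(n-1)/2}$ and the two hyperplane conditions cost $L^2$. For $n=3$, by~\eqref{cubic}, one would have to count the solutions of
$$xvs+yut+xu+ys+vt=g+1$$
with all six variables of order $g^{1/3}$. This is a problem of ternary additive divisor type, and our method does not reach it.

\end{document}
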